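# Superpolynomial volume growth of Reeb flows on slow manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Frauenfelder, Labrousse and Schlenk proved that if the homology of the based loop space of a closed manifold $M$ grows polynomially with exponent $\gamma(M)$, then every Reeb flow on $S^*M$ has slow volume growth at least $\gamma(M)-1$. They asked whether this is sharp. We show that on a class of nilmanifolds, where $\gamma(M)$ is finite, every Reeb flow has stretched exponential volume growth. For large nilpotency step, every Finsler geodesic flow has positive topological entropy. We also extend their inequality, with field coefficients, to all closed manifolds.

## 1. Introduction

Let $M$ be a closed connected manifold of dimension $d\ge2$, and let $\varphi^t$ be a smooth Reeb flow of the standard contact structure on $S^*M$. For a compact submanifold $S\subset S^*M$ put
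$$\operatorname{slowvol}(S;\varphi)=\limsup_{T\to\infty}\frac{\log\operatorname{Vol}(\varphi^TS)}{\log T}.$$
The supremum over $S$ is $\operatorname{slowvol}(\varphi)$. Let $\gamma(\pi_1M)\in[0,\infty]$ be the polynomial growth exponent of $\pi_1M$. For a field $k$ put
$$\gamma_k(M)=\gamma(\pi_1M)+\limsup_{n\to\infty}\frac{\log\sum_{j\le n}\dim H_j(\Omega\widetilde M;k)}{\log n}.$$
The invariant $\gamma(M)$ of [FLS] is defined in the same way, using minimal numbers of generators of integral homology. The manifold $M$ is *slow* if $\gamma(M)<\infty$. Slow manifolds have *finite type*, meaning that $\widetilde M$ is homotopy equivalent to a finite complex. For manifolds of finite type, $\gamma(M)=\sup_p\gamma_{\mathbb F_p}(M)$ [FLS, §2].

### Previous results

The main theorem of [FLS] states that
$$\operatorname{slowvol}(S_q^*M;\varphi)\ge\gamma(M)-1\tag{1}$$
for slow $M$. Their proof covers all $M$ of finite type, and Dahinden [D] extended the bound to positive contactomorphisms. The bound is sharp for $d\le3$. Question 7.3 of [FLS] asks whether $\gamma(M)-1$ is always the infimum of $\operatorname{slowvol}$ over Riemannian geodesic flows. Question 7.4 asks whether this infimum is finite and attained whenever the minimal entropy of $M$ vanishes.

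Macarini and Schlenk [MS] proved that exponential growth of loop space homology, filtered by length, forces positive entropy for all Reeb flows. This does not apply to nilmanifolds. On 2-step nilmanifolds, left-invariant metrics have zero entropy [B1]. On certain nilmanifolds of higher step, particular metrics with positive entropy are known [B2, BG]. I know of no earlier slow manifold on which all Reeb flows, or even all geodesic flows, satisfy a better bound than (1).

Paternain and Petean [PP2] conjectured that if $M$ has a metric of zero entropy, then $\widetilde M$ has the rational homotopy type of a finite elliptic complex. They proved this in dimensions four and five, and for nilpotent spaces.

### New results

Let $N_s$ be the free nilpotent Lie group of rank two and step $s$. Let $\Gamma_s\subset N_s$ be its standard lattice, the free nilpotent group of rank two and class $s$.

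**Theorem A.** *Let $M=\Gamma\backslash G$ be a compact nilmanifold such that $G$ has a surjective Lie group homomorphism onto $N_{25}$. Then for every Reeb flow on $S^*M$ and every $q\in M$,*
$$\limsup_{T\to\infty}\ T^{-1/7}\log\operatorname{Vol}(\varphi^TS_q^*M)>0.$$
*In particular $\operatorname{slowvol}(S_q^*M;\varphi)=\infty$.*

Nilmanifolds are aspherical with nilpotent fundamental group, so they are slow. Theorem A therefore improves the finite bound (1) to $\infty$ on these manifolds. Nilmanifolds are also orientable, and they carry free circle actions, so their minimal entropy is zero [PP1]. Hence **Questions 7.3 and 7.4 of [FLS] both have negative answers.**

**Theorem B.** *There is an integer $s$ with the following property. If $M$ is any closed manifold such that $\pi_1M$ surjects onto $\Gamma_s$, then every Finsler geodesic flow on $M$, reversible or not, has positive topological entropy.*

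Thus $\Gamma_s\backslash N_s$ is an aspherical manifold with fundamental group of polynomial growth that has no Riemannian metric of zero entropy.

**Theorem C.** *For every closed connected $M$, every field $k$, every Reeb flow on $S^*M$ and every $q\in M$,*
$$\operatorname{slowvol}(S_q^*M;\varphi)\ge\gamma_k(M)-1.$$
*If $\pi_1M$ has polynomial growth and $\dim H_*(\widetilde M;k)=\infty$, then every Reeb flow on $S^*M$ has positive topological entropy.*

Theorem C contains (1) and needs no finiteness hypothesis. It also implies the Paternain–Petean conjecture in all dimensions, unless $\pi_1M$ has intermediate growth (Corollary 6.2).

**What is not claimed.** I do not prove positive entropy for the non-convex Reeb flows in Theorem A. The numbers $25$ and $1/7$ are not claimed to be optimal, and $s$ is not computed. If $H_*(\widetilde M;\mathbb Z)$ is infinitely generated while $\sup_k\gamma_k(M)<\infty$, then $\gamma(M)=\infty$ but Theorem C gives only a finite bound.

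**Method.** The path spaces of a nilmanifold have contractible components, so Theorem A cannot come from their homology. We find endpoints for which the space of *almost fastest* paths has many components. To detect these for a non-convex flow, we need to know how far the flow can travel in a given time, up to an additive constant. This is Proposition 3.1.

That proposition is in the spirit of Viterbo's symplectic homogenization [V]. Its proof adapts the averaging argument of Guillermou and Vichery [GV] from compact groups to towers of circle bundles. It also uses the principle that spectral bounds give interleavings, as in [KiS]. The mechanism of §4 is related to the rigid horizontal curves of Bryant and Hsu [BH]. Section 5 uses the classical method of minimizing in homotopy classes; compare [ADMM].

## 2. The kernel of a Reeb flow

Sheaves are complexes of sheaves of $k$-vector spaces, and all functors are derived. We write $SS$ for microsupport. We use the standard microsupport estimates for external products, proper direct images and non-characteristic restrictions [KS, §5.4], and the following two facts.

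**Morse theory** [KS, 5.4.19, 5.4.20, §7.5]. Let $\mathcal K$ have compact support in a manifold $Z$, and let $\psi$ be a smooth function. If the graph of $d\psi$ avoids $SS(\mathcal K)$ over $\{\psi\ge a\}$, then $H^*(Z;\mathcal K)\cong H^*(\{\psi<a\};\mathcal K)$. Suppose instead that over $\{\psi\ge a\}$ there are just $\nu$ intersection points, none over $\{\psi=a\}$, and that each is a transverse intersection with a Lagrangian along which $\mathcal K$ is simple. Then the total dimensions of these two groups differ by at most $\nu$.

**Cut-off** [KS, 5.2.3, 3.5.3]. Let $\mathcal E$ be a sheaf on $\mathbb R^2$ with $SS(\mathcal E)\subset\{|\xi|\le b\sigma\}$, where $(\xi,\sigma)$ are dual to $(a,t)$. Put $\mathsf C=\{t\le-b|a|\}$. Then restriction $H^*(Z+\mathsf C;\mathcal E)\to H^*(Z;\mathcal E)$ is an isomorphism for every compact convex $Z$.

Extend $\varphi^t$ to $T^*M\setminus0$ as the flow of a positive Hamiltonian $H$, homogeneous of degree one. By Guillermou–Kashiwara–Schapira [GKS], there is a unique locally bounded sheaf $K$ on $M\times M\times\mathbb R$ whose slice $K_0$ is the constant sheaf on the diagonal and whose nonzero microsupport is
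$$\{(x,\xi;\ y,-\eta;\ t,H(x,\xi)):\ (y,\eta)=\varphi^t(x,\xi)\}.$$
The same holds on $\widetilde M$. We have $K_t\circ K_{t'}\cong K_{t+t'}$, and $K_t$ is supported in $\{\operatorname{dist}(x,y)\le C|t|\}$. The sheaves $K(x,\cdot,\cdot)$ and $K_t(x,\cdot)$ are simple along their Lagrangians; see also [G, Part 2].

A constant rescaling of time does not affect our theorems. So we assume that time $1$ is as short as needed.

Let $\Pi=(\widetilde M\times\widetilde M)/\pi_1M$, with first projection $\mathrm{pr}:\Pi\to M$. The kernels $K_{\pm1}$ are supported near the diagonal, so they lift canonically to $\Pi$. Define $K_\tau$ on $\Pi$, for $\tau\in\mathbb Z$, as their convolution powers, where
$$(K\circ K')(x,z)=R\Gamma_c\big(y\in\widetilde M;\ K(x,y)\otimes K'(y,z)\big).$$
These sheaves have compact support and satisfy the group law. By uniqueness, they pull back to the kernels of the lifted flow on $\widetilde M$. Since $H$ is conserved,
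$$C^{-1}|\eta|\le|\xi|\le C|\eta|\quad\text{on }SS(K_\tau),\text{ with }C\text{ independent of }\tau.\tag{2}$$

The direct image of $K$ along the variable $y$ has microsupport in the zero section, so it is constant. Hence there are sections $\theta_{\pm1}\in H^0(\Pi;K_{\pm1})$ inducing isomorphisms $k_M\cong\mathrm{pr}_*K_{\pm1}$. Their tensor powers are sections $\theta_\tau\in H^0(\Pi;K_\tau)$, and by the projection formula
$$\theta_\tau:\ k_M\xrightarrow{\ \sim\ }\mathrm{pr}_*K_\tau.\tag{3}$$

**Lemma 2.1.** *There is $r_0>0$ such that $\theta_1:k_\Pi\to K_1$ is an isomorphism over $\{\operatorname{dist}(x,y)\le r_0\}$.*

*Proof.* Work in a chart around $x$. If $(y,\eta)=\varphi^t(x,\xi)$, Euler's identity gives $\langle\eta,y-x\rangle=tH(y,\eta)+O(t^2)|\eta|$. Since time $1$ is short, there is a uniform $r_0>0$ such that $\langle\eta,y-y'\rangle>0$ whenever $(y,-\eta)\in SS(K_1(x,\cdot))$ is nonzero and $\operatorname{dist}(x,y')\le r_0$.

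So the differential of $y\mapsto|y-y'|^2$ avoids this microsupport for $y\neq y'$. By Morse theory, $R\Gamma(K_1(x,\cdot))$ maps isomorphically to the stalk at $y'$. Now use (3). ∎

## 3. A disc of attainable displacements

In §§3–4, $M=\Gamma\backslash G$ carries a left-invariant metric and $k=\mathbb F_2$. Identify $\Pi$ with $M\times G$ through the pairs $(x,xg)$. Let $\Delta:G\to\mathbb R^2$ be a surjective homomorphism, regarded also as a function on $\Pi$.

**Proposition 3.1.** *There are $c,C>0$ such that for every large integer $\tau$ there exist $r\in[c\tau,C\tau]$ and a unit vector $p_0\in\mathbb R^2$ with the following properties.*

(a) *The restriction of $\theta_\tau$ to $\{\langle p_0,\Delta\rangle\ge r+C\}$ is zero.*

(b) *For every $v\in\mathbb R^2$ with $|v|\le r$, the morphism $\theta_\tau:k_M\to\mathrm{pr}_*(K_\tau|_{\{\Delta=v\}})$ has a left inverse.*

Fix a unit vector $p$ and put $f=-\langle p,\Delta\rangle$. Define the finite numbers
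$$a=\sup\{t:\theta_\tau|_{\{f\le t\}}=0\},\qquad a'=\sup\{t:\theta_{-\tau}|_{\{f\le t\}}=0\}.$$
All constants in this section are independent of $p$ and $\tau$.

**Lemma 3.2.** *There is $C_0>0$ with $a+a'\ge-C_0$.*

*Proof.* Let $\mathcal E$ be the direct image of $K_\tau\boxtimes K_{-\tau}\boxtimes k_{[0,\infty)}$ under the map $\Pi\times\Pi\times\mathbb R\to M\times M\times\mathbb R$ given by
$$\big((x,y),(y',x'),s\big)\longmapsto\big(x,\ x',\ s+f(x,y)+f(y',x')\big).$$
This map is proper on the support. Let $\omega$ be the left-invariant form $-d\langle p,\Delta\rangle$ on $G$. A covector $(\xi,\xi',\sigma)$ pulls back to
$$(\xi-\sigma\omega,\ \sigma\omega;\ -\sigma\omega,\ \xi'+\sigma\omega;\ \sigma).$$
By (2),
$$SS(\mathcal E)\subset\{|\xi|+|\xi'|\le C\sigma\}.\tag{4}$$

For closed $Y\subset M\times M$, put $P_t(Y)=H^*(Y\times(-\infty,t];\mathcal E)$. This is the cohomology of $K_\tau\boxtimes K_{-\tau}$ on the set
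$$\{(x,x')\in Y,\ \ f(x,y)+f(y',x')\le t\}.$$

A Mal'cev basis presents $M$ as a tower of principal circle bundles $M=M_d\to\dots\to M_0=\mathrm{pt}$. Let $Y_j=M\times_{M_j}M$. We prove by descending induction that there are constants $c_j\ge0$ such that
$$P_t(Y_j)\to P_{t-c_j}(Y_j)\ \text{ is zero for all }t<0.\tag{5}$$
The set $Y_d$ is the diagonal. Since $K_{-\tau}\circ K_\tau=K_0$ and $f$ is additive, $P_t(Y_d)=0$ for $t<0$.

Assume (5) for $j$. Taking the difference in the circle fibre of $M_j\to M_{j-1}$ defines a submersion $Y_{j-1}\to\mathbb R/\mathbb Z$, whose fibre over $0$ is $Y_j$. Restrict $\mathcal E$ to $Y_{j-1}\times\mathbb R$, which is non-characteristic by (4). Then push it forward to $\mathbb R/\mathbb Z\times\mathbb R$ and lift it to $\mathbb R^2$.

The resulting sheaf $\mathcal E'$ vanishes for $t\ll0$. Its microsupport lies in $\{|\xi|\le b\sigma\}$ for a uniform $b$. The cut-off lemma therefore applies to $A_t=[0,1]\times(-\infty,t]$ and to $B_t=\{0\}\times(-\infty,t]$. We have $H^*(B_t;\mathcal E')=P_t(Y_j)$ and
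$$A_t+\mathsf C\ \supset\ B_t+\mathsf C\ \supset\ B_{t-c_j}+\mathsf C\ \supset\ A_{t-c_j-b}.$$
So $H^*(A_t;\mathcal E')\to H^*(A_{t-c_j-b};\mathcal E')$ is zero for $t<0$. Cutting the circle at $0$ gives exact sequences, natural in $t$,
$$P_t^{*-1}(Y_j)\to P_t^*(Y_{j-1})\to H^*(A_t;\mathcal E').$$
Hence (5) holds for $j-1$, with $c_{j-1}=2c_j+b$.

For $j=0$, we conclude that $\theta_\tau\times\theta_{-\tau}$ vanishes on $\{f(x,y)+f(y',x')\le-c_0-1\}$. If $t>a$ and $t'>a'$, the Künneth formula shows that it is nonzero on $\{f\le t\}\times\{f\le t'\}$. Thus $t+t'>-c_0-1$, and we may take $C_0=c_0+1$. ∎

**Lemma 3.3.** *Put $C_1=C_0+2$. For $t>a$, the restriction morphism factors as*
$$\mathrm{pr}_*(K_\tau|_{\{f\le t+C_1\}})\xrightarrow{\ \beta\ }k_M\xrightarrow{\ \theta_\tau\ }\mathrm{pr}_*(K_\tau|_{\{f\le t\}}),$$
*where $\beta\circ\theta_\tau=\mathrm{id}$.*

*Proof.* Define functors on sheaves on $M\times\mathbb R$ by
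$$(\Phi_\tau\mathcal F)(x,t)=R\Gamma_c\big(y\in G;\ K_\tau(x,y)\otimes\mathcal F(y,t-f(x,y))\big).$$
They commute with translations in $t$, and $\Phi_{-\tau}$ is inverse to $\Phi_\tau$. Put $\mathbf 1_b=k_{M\times[b,\infty)}$. The restriction of $\Phi_\tau\mathbf 1_b$ to $M\times\{t\}$ is $\mathrm{pr}_*(K_\tau|_{\{f\le t-b\}})$.

Let $b=a-1$ and $b'=-C_1-b$. Lemma 3.2 gives $b'<a'$. The section of $\Phi_\tau\mathbf 1_0$ induced by $\theta_\tau$ vanishes on $M\times(-\infty,b)$. It therefore factors through a morphism $\alpha:\mathbf 1_b\to\Phi_\tau\mathbf 1_0$.

In the same way we get $\mathbf 1_{b'}\to\Phi_{-\tau}\mathbf 1_0$. Translating this morphism by $b$ and applying $\Phi_\tau$ gives $\beta:\Phi_\tau\mathbf 1_{-C_1}\to\mathbf 1_b$.

By (3) and compactness of the supports, $\alpha$ and $\beta$ are isomorphisms for $t\gg0$. So $\alpha\beta$ is the nonzero element of
$$\operatorname{Hom}(\Phi_\tau\mathbf 1_{-C_1},\Phi_\tau\mathbf 1_0)=\operatorname{Hom}(\mathbf 1_{-C_1},\mathbf 1_0)=\mathbb F_2.$$
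That is, $\alpha\beta$ is the restriction morphism. Restricting to $M\times\{t\}$ gives the factorization.

Finally, $\theta_\tau\beta\theta_\tau=\theta_\tau|_{\{f\le t\}}$ is nonzero because $t>a$. So $\beta\theta_\tau$ is the nonzero element of $\operatorname{End}(k_M)=\mathbb F_2$. ∎

*Proof of Proposition 3.1.* Write $h(p)=-a$. Thus $\theta_\tau$ is nonzero on $\{\langle p,\Delta\rangle\ge t\}$ for $t<h(p)$, and zero there for $t>h(p)$. The bound on the support gives $h(p)\le C\tau$.

Choose $g\in G$ with $\operatorname{dist}(1,g)\le r_0$ and $\langle p,\Delta(g)\rangle\ge c$. The germ of $\theta_\tau$ at $(x,xg^\tau)$ restricts, at the sequence $x,xg,\dots,xg^\tau$, to a tensor product of germs of $\theta_1$. These are nonzero by Lemma 2.1. Hence $h(p)\ge c\tau$.

Put $C_2=C_1+2$ and $r=\inf h-2C_2-1$. Choose $p_0$ with $h(p_0)<\inf h+1$. This gives (a) and the bounds on $r$.

For (b), let $D\subset\mathbb R^2$ be a closed disc centred at $0$ that contains $\Delta(\operatorname{supp}K_\tau)$. On $M\times D$ choose a distinguished triangle
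$$k\xrightarrow{\ \theta_\tau\ }(\mathrm{pr},\Delta)_*K_\tau\to Q\xrightarrow{\ \partial\ }k[1].$$
For a compact space $A$ mapping to $D$, let $Q(A)$ and $k(A)$ be the direct images on $M$ of the pullbacks of $Q$ and $k$ to $M\times A$. By (3), $Q(D)=0$.

For $t<h(p)$, the set $D(p,t)=D\cap\{\langle p,\cdot\rangle\ge t\}$ is nonempty and convex. We claim that
$$Q(D(p,t-C_1))\to Q(D(p,t))\ \text{ is zero}.\tag{6}$$
Indeed, by Lemma 3.3 the middle term of the triangle over $D(p,t-C_1)$ maps to $Q(D(p,t-C_1))$ by a split epimorphism. Its restriction morphism factors through $\theta_\tau$, so its composite with the map to $Q(D(p,t))$ vanishes.

Fix $v$ with $|v|\le r$. For $0\le t\le2C_2$ put
$$I_t=\{(p,v')\in S^1\times D:\ \langle p,v'-v\rangle\ge t\}.$$
The fibres of $I_t\to S^1$ are nonempty and convex. So the restrictions $k(I_0)\to k(I_t)$ are isomorphisms.

Let $J\subset S^1$ be a point or a sufficiently short closed arc, and let $p\in J$. For $t\in\{0,C_2\}$,
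$$I_t|_J\supset J\times D(p,\langle p,v\rangle+t+1)\supset J\times D(p,\langle p,v\rangle+t+1+C_1)\supset I_{t+C_2}|_J.$$
By (6), $Q(I_t|_J)\to Q(I_{t+C_2}|_J)$ is zero.

Subdivide $S^1$ into such arcs, and consider the Mayer–Vietoris triangles
$$Q(I_t)\to\bigoplus_{\text{arcs }J}Q(I_t|_J)\to\bigoplus_{\text{vertices }J}Q(I_t|_J)\xrightarrow{+1}.$$
The morphism $Q(I_0)\to Q(I_{C_2})$ becomes zero in the middle term. It therefore factors through the shifted vertex term, which the next restriction kills. So $Q(I_0)\to Q(I_{2C_2})$ is zero. Since $k(I_0)\cong k(I_{2C_2})$, it follows that $\partial:Q(I_0)\to k(I_0)[1]$ is zero.

Now consider the other projection $\varpi:I_0\to D$. Its fibre over $v$ is a circle, and all other fibres are closed half-circles. This gives a triangle $k_D\to\varpi_*k\to k_{\{v\}}[-1]\xrightarrow{+1}$. Since $Q(D)=0$, the induced morphism $Q(I_0)\to Q(\{v\})[-1]$ is an isomorphism. By naturality, $\partial:Q(\{v\})\to k(\{v\})[1]$ is zero. This is equivalent to (b). ∎

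## 4. Proof of Theorem A

Let $\rho:G\to N_{25}$ be surjective. Identify the first layer of the Lie algebra of $N_{25}$ with its abelianization $\mathbb R^2$, and let $\Delta$ be $\rho$ followed by abelianization.

Let $n$ be a large integer. In this section $c,C$ denote positive constants independent of $n$. Put
$$\tau=n^2,\qquad m=n^5,\qquad Y=n^7,\qquad \kappa=1-\frac{C_\circ}{n^2},\qquad R=\frac{\kappa m}{2\pi n}\asymp n^4,$$
where $C_\circ=(64\pi^2)^2$. Take $r,p_0$ from Proposition 3.1. Then $W=rp_0$ and $X=rp_0^\perp$ are free generators of the Lie algebra of $N_{25}$.

### 4.1. A control system

For $\zeta\in\mathbb R^2$ put
$$V(\zeta)=\big((\zeta_1^2+\zeta_2^2-1)(4\zeta_1^2+\zeta_2^2-1)\big)^2.$$
The zero set of $V$ is the union of a circle and an ellipse, both passing through $\zeta_*=(0,1)$. Call the points $(0,0)$ and $(3/4,0)$ the *holes*, and let $O$ be their complement in $\mathbb R^2$. The ellipse surrounds only the first hole and the circle surrounds both. These two loops form a free basis of $\pi_1(O,\zeta_*)$.

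On $\mathbb R^5$ with coordinates $(w,x,y,u,z)$, put $\zeta=(u/(YR),\,y/Y)$ and
$$\overline W=\partial_w+x\partial_y+y\partial_u+V(\zeta)\partial_z,\qquad \overline X=\partial_x.$$
Give the coordinates the weights $1,1,2,3,25$. Both fields lower the weighted degree of polynomials by at least one. So they generate a Lie algebra of complete vector fields that is nilpotent of step at most $25$. Hence $W\mapsto\overline W$, $X\mapsto\overline X$ integrates to a right action of $N_{25}$. Define
$$\Psi:G\to\mathbb R^5,\qquad \Psi(g)=(0,0,Y,0,0)\cdot\rho(g).$$

Choose a compact $B_1\subset G$ with $\operatorname{supp}K_1\subset M\times B_1$. Let $B$ be the set of products of $\tau$ elements of $B_1$, so that $\operatorname{supp}K_\tau\subset M\times B$. A *chain* is a sequence $(g_1,\dots,g_m)$ of elements of $B$, and its *endpoint* is $g_1\cdots g_m$. Write $w(j),\dots,z(j),\zeta(j)$ for the coordinates of $\Psi(g_1\cdots g_j)$. Then
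$$\Delta(g_j)=\big(w(j)-w(j-1)\big)W+\big(x(j)-x(j-1)\big)X.$$

By Chow's theorem and compactness, every point of $\rho(B_1)$ is reached by a horizontal path of length at most $C$. So every point of $\rho(B)$ is reached by one of length at most $C\tau\le Cr$. The coordinates of a chain therefore extend to Lipschitz functions on $[0,m]$ satisfying
$$|\dot w|,|\dot x|\le C,\qquad \dot y=x\dot w,\qquad \dot u=y\dot w,\qquad \dot z=V(\zeta)\dot w.\tag{7}$$

For $\sigma\in\{1,2\}^n$, define $U$ on $[0,2\pi n]$ by
$$U(t)=\sin(\sigma_it)/\sigma_i\qquad\text{for }t\in[2\pi(i-1),2\pi i].$$
Then $U$ is $C^2$, $U''$ is $4$-Lipschitz, and $U''(0)=0$. The loop $\ell_\sigma=(U,U')$ runs once around the circle for each letter $1$, and twice around the ellipse for each letter $2$. These $2^n$ loops represent distinct elements of $\pi_1(O,\zeta_*)$.

**Lemma 4.1.** *For each $\sigma$ there are $v_1,\dots,v_m\in\mathbb R^2$ with $|v_j|\le r$ such that every chain with $\Delta(g_j)=v_j$ for all $j$ satisfies*
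$$w(m)=\kappa m,\qquad|\zeta(j)-\ell_\sigma(\kappa j/R)|\le C/n,\qquad|z(m)|\le Cn^3.$$

*Proof.* Put $t_j=\kappa j/R$. Choose the $v_j$ so that $w(j)=\kappa j$ and $x(j)=(Y/R)U''(t_j)$. The increments of $x$ are at most $4Y/R^2\le64\pi^2/n$. By the choice of $\kappa$, we get $|v_j|\le r$. Also $|x|\le Cn^3$.

By (7),
$$y(j+1)-y(j)=\kappa x(j)+O(1),\qquad u(j+1)-u(j)=\kappa y(j)+O(n^3).$$
By Taylor's formula, the sequences $YU'(t_j)$ and $YRU(t_j)$ satisfy the same relations, with the same initial values. Summing gives
$$|y(j)-YU'(t_j)|\le Cn^5,\qquad|u(j)-YRU(t_j)|\le Cn^{10}.$$
Since $Y=n^7$ and $YR\asymp n^{11}$, this proves the estimate for $\zeta(j)$.

Between consecutive integer times, $\zeta$ moves by $O(n^{-4})$. Since $V$ is the square of a polynomial vanishing on $\ell_\sigma$, we get $V(\zeta(t))\le Cn^{-2}$ for all $t$. Hence $|z(m)|\le Cmn^{-2}=Cn^3$. ∎

Let $\mathcal P_\sigma$ be the compact set of chains in Lemma 4.1. Define a function on $G$ by
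$$\psi=\Big(\frac{(w-\kappa m)^2+z^2}{A^2n^6}+100\,|\zeta-\zeta_*|^2\Big)\circ\Psi.$$
Fix the constant $A$ so that, for large $n$, we have $\psi\le1$ at the endpoint of every chain in every $\mathcal P_\sigma$.

Call a chain *admissible* if $\langle p_0,\Delta(g_j)\rangle\le r+C$ for all $j$, with the constant of Proposition 3.1(a). The chains in $\mathcal P_\sigma$ are admissible.

**Lemma 4.2.** *For large $n$, consider an admissible chain with $\psi\le4$ at its endpoint. Then every $\zeta(j)$ has distance at least $1/20$ from the holes, and $|\zeta(j)-\zeta(j-1)|\le Cn^{-7/2}$.*

*Proof.* Every increment $w(j)-w(j-1)$ is at most $1+Cn^{-2}$, and the sum of the increments is at least $m-Cn^3$. Hence the numbers $e_j=|w(j)-w(j-1)-1|$ satisfy
$$\sum_je_j\le Cn^3.\tag{8}$$

Put $\delta=\sqrt Y=n^{7/2}$. Divide $[0,m]$ into at most $n^{3/2}$ intervals with integer endpoints and lengths between $\delta$ and $2\delta$. For one such interval $J$, put $\mu=\max(1,\max_J|\zeta|)$. Sums over $J$ run over its unit steps.

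On $J$, the function $x$ varies by $O(\delta)$. So the increment of $y$ over $J$ equals the initial value of $x$ times the increment of $w$, up to $O(\delta^2)$. The increment of $w$ is at least $\delta/2$ by (8), and that of $y$ is at most $2\mu\delta^2$ in absolute value. Hence $|x|\le C\mu\delta$ on $J$. Since $R\ge\delta$, (7) gives
$$|\dot\zeta|\le C\mu/\delta\quad\text{on }J.\tag{9}$$
Consequently $0\le V(\zeta)\le C\mu^8$ and $|\frac d{dt}V(\zeta)|\le C\mu^8/\delta$ on $J$. The increment of $z$ over $J$ is therefore at least
$$\sum_JV(\zeta(j))-C\mu^8\Big(1+\sum_Je_j\Big).\tag{10}$$

Call $J$ *bad* if $\mu\ge10$, or if $\zeta(J)$ comes within $1/20$ of a hole. If $\mu\ge10$, then (9) gives at least $c\delta$ integers in $J$ with $|\zeta(j)|\ge\mu/2$. If $J$ is bad and $\mu<10$, then (9) gives at least $c\delta$ integers with $\zeta(j)$ within $1/10$ of a hole. In both cases $V(\zeta(j))\ge c\mu^8$ at these integers.

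So on a bad interval, (10) is at least $\mu^8(c\delta-Cn^3)\ge c\delta/2$. On any other interval it is at least $-C(1+\sum_Je_j)$. If some interval is bad, summing gives
$$z(m)\ge cn^{7/2}-Cn^3.$$
For large $n$ this contradicts $|z(m)|\le2An^3$. Hence no interval is bad, and (9) finishes the proof. ∎

Let $\mathcal A$ be the set of chains in Lemma 4.2. For such a chain $|\zeta(m)-\zeta_*|\le1/5$, so the closed polygon with vertices $\zeta_*=\zeta(0),\zeta(1),\dots,\zeta(m),\zeta_*$ lies in $O$. Its homotopy class is a locally constant function
$$\mathcal A\to\pi_1(O,\zeta_*).$$
By Lemma 4.1, this function equals $[\ell_\sigma]$ on $\mathcal P_\sigma$.

### 4.2. Independent cohomology classes

Put $T=m\tau=n^7$. Fix a lift $x_0\in G$ of $q$, and let $\mathcal K$ be the sheaf $g\mapsto K_T(x_0,x_0g)$ on $G$.

**Lemma 4.3.** *The restriction $H^0(\{\psi\le4\};\mathcal K)\to H^0(\{\psi\le1\};\mathcal K)$ has rank at least $2^n$.*

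*Proof.* Write $x_j=x_0g_1\cdots g_j$. The sheaf $\mathcal K$ is the direct image under the endpoint map of
$$\mathcal L=\bigotimes_{j=1}^mK_\tau(x_{j-1},x_j),$$
a sheaf on the compact space of chains. Let $\Theta=\theta_\tau^{\otimes m}\in H^0(\mathcal L)$.

We first show that $\Theta|_{\mathcal P_\sigma}\neq0$. Push $\mathcal L|_{\mathcal P_\sigma}$ forward along the map that forgets $g_m$. By base change and the projection formula, the last tensor factor becomes the pullback under $x_{m-1}$ of $\mathrm{pr}_*(K_\tau|_{\{\Delta=v_m\}})$. The left inverse of Proposition 3.1(b) then sends $\theta_\tau^{\otimes m}$ to $\theta_\tau^{\otimes(m-1)}$. Repeating this $m$ times sends $\Theta|_{\mathcal P_\sigma}$ to $1\in k$.

Next, by Proposition 3.1(a), the morphism $\theta_\tau:k_\Pi\to K_\tau$ factors through the constant sheaf on $\{\langle p_0,\Delta\rangle\le r+C\}$. So $\Theta$ factors through the constant sheaf on the closed set of admissible chains. This gives a linear map
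$$H^0(\mathcal A;k)\to H^0(\{\psi\le4\};\mathcal K).$$
Let $\Theta_\sigma$ be the image of the indicator function of the chains of class $[\ell_\sigma]$. Regarded as a section of $\mathcal L$, it restricts to $\Theta|_{\mathcal P_\sigma}\ne0$ on $\mathcal P_\sigma$, and to zero on $\mathcal P_{\sigma'}$ for $\sigma'\ne\sigma$. All the sets $\mathcal P_\sigma$ lie over $\{\psi\le1\}$. So the $\Theta_\sigma$ remain linearly independent there. ∎

### 4.3. From cohomology to volume

Identify $G$ with $\mathbb R^d$ by exponential coordinates. The support of $\mathcal K$ lies in a ball of radius $n^C$. Both $\Psi$ and $\psi$ are polynomial, with bounded degree and coefficients of size at most $n^C$.

The Lie algebra generated by $\overline W$ and $\overline X$ contains
$$\overline W,\quad\partial_x,\quad[\overline X,\overline W]=\partial_y,\quad[\partial_y,\overline W]=\partial_u+(\partial_yV)\partial_z,\quad(\operatorname{ad}\partial_y)^8\,\overline W=8!\,Y^{-8}\partial_z.$$
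These fields span $\mathbb R^5$, and they give a right inverse of $d\Psi$ of norm at most $n^C$ on $\operatorname{supp}\mathcal K$. It follows that $|d\psi|\ge n^{-C}$ on $\operatorname{supp}\mathcal K\cap\{\psi\ge1\}$.

Put $\psi_e=\psi+\langle e,\cdot\rangle$ for $e\in\mathbb R^d$. For a suitable constant $C'$ and all $|e|\le n^{-C'}$, we have $|\psi_e-\psi|\le1/2$ on $\operatorname{supp}\mathcal K$, and $d\psi_e\ne0$ on $\operatorname{supp}\mathcal K\cap\{\psi_e\ge2\}$.

Let $\Lambda$ be the nonzero microsupport of $\mathcal K$. Up to translation and the antipodal map, it is the cone over a lift of $\varphi^TS_q^*M$. Consider the map
$$\epsilon:\Lambda\to\mathbb R^d,\qquad\epsilon(g,\xi)=\xi-d\psi(g).$$
Let $e$ be a regular value of $\epsilon$ with $|e|\le n^{-C'}$. Over $\{\psi_e\ge2\}$, the graph of $d\psi_e$ meets $SS(\mathcal K)$ in a finite number $\nu(e)$ of points. All of them are transverse intersections with $\Lambda$.

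By (3), $H^*(G;\mathcal K)=k$. So for generic $t\in(2,3)$, Morse theory gives
$$\dim H^*(\{\psi_e<t\};\mathcal K)\le1+\nu(e).$$
The restriction in Lemma 4.3 factors through this group. Hence $\nu(e)\ge2^n-1$ for almost every $e$ with $|e|\le n^{-C'}$.

All these intersection points lie in $\Lambda\cap\{|\xi|\le n^C\}$, where $\epsilon$ is $n^C$-Lipschitz. The Euclidean volume of this set is at most $n^C\operatorname{Vol}(\varphi^TS_q^*M)$, because Euclidean and left-invariant metrics differ by polynomial factors. The area formula now gives
$$\operatorname{Vol}(\varphi^{n^7}S_q^*M)\ge n^{-C}\,2^n$$
for all large $n$. This proves Theorem A. ∎

## 5. Proof of Theorem B

Subtracting a closed one-form from a Finsler metric does not change its unparametrized geodesics. On a $\mathbb Z^2$-cover of $M$, we construct such a form that makes travel along a large planar graph very cheap.

**Step 1: the choice of $s$.** Let $\mathsf G\subset\mathbb R^2$ be the union of the boundaries of $[0,1]^2$ and $[1,2]\times[0,1]$. Let $U_a$ be its closed $a$-neighbourhood in the maximum norm, and put $U=U_{1/4}$. The group $\pi_1(U,0)$ is free of rank two. Let $\delta\le1/100$ be an absolute constant, to be fixed in Step 5.

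For each of the 14 oriented unit edges $e$, shorten $e$ by $3\delta$ at both ends and translate it by $\delta$ to its right. Call the result the *lane* of $e$. The lanes are pairwise disjoint and lie in the interior of $U_{2\delta}$. By the Weierstrass theorem there are polynomials $b_e$ such that, on $U$:

- $b_e\ge0$ and $\sum_eb_e\le1-\delta$;
- $b_e\ge1-2\delta$ on the lane of $e$;
- $\sum_eb_e\le1/4$ outside the interior of $U_{2\delta}$.

Set $s=1+\max_e\deg b_e$.

**Step 2: normalizing the metric.** Let $F$ be a Finsler metric on $M$. Choose a smooth based map $M\to\Gamma_s\backslash N_s$ inducing the given surjection. On the associated connected $\mathbb Z^2$-cover it lifts to
$$\hat f:\widehat M\to[\Gamma_s,\Gamma_s]\backslash N_s.$$
Abelianization gives a proper equivariant map $P:\widehat M\to\mathbb R^2$, with $P(o)=0$ at the base point $o$.

Let $d_F$ be the distance on $\widehat M$. By subadditivity, the stable norm $\|v\|=\lim_j d_F(o,(jv)\cdot o)/j$ exists for $v\in\mathbb Z^2$, and $\|v\|\le d_F(o,v\cdot o)$. It extends to a possibly asymmetric norm on $\mathbb R^2$. We have $d_F(a,b)\ge\|P(b)-P(a)\|-O(1)$, and $d_F(a,b)/\|P(b)-P(a)\|\to1$ uniformly as the denominator tends to infinity.

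Let $\mathcal D=\{p:\langle p,\cdot\rangle\le\|\cdot\|\}$. For $p\in\operatorname{int}\mathcal D$ there is a smooth function $u_p$ on $M$ such that
$$\omega_p:=\langle p,dP\rangle+du_p<F\quad\text{on nonzero vectors}.$$
To see this, take $p'=(1+\varepsilon)p\in\mathcal D$ with $\varepsilon>0$. The function
$$a\mapsto\inf_{v\in\mathbb Z^2}\big(\langle p',v\rangle+d_F(v\cdot o,a)\big)$$
is finite and $1$-Lipschitz for $d_F$. It differs from $\langle p',P\rangle$ by a function on $M$. Divide by $1+\varepsilon$ and smooth.

By John's theorem, we can choose linear coordinates and a point $p_*$ such that $\mathcal D$ contains the closed unit disc about $p_*$ in its interior, and lies in the disc of radius $3$ about $p_*$. Replace $F$ by $F-\omega_{p_*}$. This only reparametrizes the geodesic flow, which does not affect positivity of entropy. We may thus assume $p_*=0$, so that
$$|v|\le\|v\|\le3|v|.$$
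Use these coordinates in Step 1. Regard each edge $e$ as a unit vector, and choose $p_e\in\operatorname{int}\mathcal D$ with $\langle p_e,e\rangle\ge\|e\|-\delta$. Define the polynomial one-form
$$\mathsf A=\mathsf A_1dx_1+\mathsf A_2dx_2=\sum_eb_e\langle p_e,dx\rangle.$$

**Step 3: a closed form.** Let $\lambda$ be large, depending on $F$. On $\mathbb R^2\times\mathbb R$ consider the two fields $\partial_{x_i}+\mathsf A_i(x/\lambda)\partial_z$. A bracket of length $j\ge2$ has the form $\lambda^{1-j}b(x/\lambda)\partial_z$, where $b$ is a polynomial of degree at most $s-j$. So these fields define a right action of $N_s$.

Let $z(g)$ be the last coordinate of $0\cdot g$. The action commutes with translations in $z$, so $z(g'g)=z(g')+z(g)$ for $g'\in[N_s,N_s]$. Hence $dz$ descends to $[\Gamma_s,\Gamma_s]\backslash N_s$. Evaluating on left-invariant fields shows that $dz=\sum_i\mathsf A_i(x/\lambda)dx_i+O(1/\lambda)$ over $\lambda U$.

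Put $P_\lambda=P/\lambda$. On $P_\lambda^{-1}(U)$, the closed form $\eta=\hat f^*dz+d\big(\sum_eb_e(P_\lambda)u_{p_e}\big)$ satisfies
$$\eta=\sum_eb_e(P_\lambda)\,\omega_{p_e}+O(1/\lambda).$$
So for large $\lambda$, the metric $L=F-\eta$ satisfies
$$L\ge\tfrac\delta2F\ \text{ over }U,\qquad L\ge\tfrac12F\ \text{ over }U\setminus\operatorname{int}U_{2\delta}.\tag{11}$$

**Step 4: cheap paths.** Suppose the segment $S$ from $P_\lambda(a)$ to $P_\lambda(b)$ lies in $U_{1/8}$. Subdivide $\lambda S$ into pieces of length about $\sqrt\lambda$. Choose points of $\widehat M$ projecting within bounded distance of the division points, and join them by minimizing $F$-geodesics. The resulting path from $a$ to $b$ has projection within $o(1)$ of $S$. By Steps 2 and 3, its $L$-length is
$$\lambda\Big(\int_S(\|\cdot\|-\mathsf A)+o(1)\Big),$$
uniformly as $\lambda\to\infty$. The integrand is always at most $6$ per unit length. Along a lane, in its own direction, it is at most $10\delta$.

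It follows that there is an absolute constant $C_*$, independent of $\delta$, such that for large $\lambda$:

> $(*)$ Let $a,b$ lie over $U_{2\delta}$. Consider a path in $U$ from $P_\lambda(a)$ to $P_\lambda(b)$ made of $j\ge1$ pieces of diameter at most $1/10$. It is homotopic in $U$, with fixed endpoints, to the projection of a path from $a$ to $b$ of $L$-length at most $C_*\delta\lambda j$.

Indeed, retract the path to $\mathsf G$ and straighten it. This gives $O(j)$ subsegments of oriented edges. Replace them by subsegments of the corresponding lanes, connected by segments of length $O(\delta)$. Then apply the preceding estimate to each segment.

**Step 5: minimizers.** Fix $\delta<\min(1/100,1/(50C_*))$. For $\sigma\in\pi_1(U,0)$, minimize $L$-length among loops at $o$ in the compact set $P_\lambda^{-1}(U)$ whose projection represents $\sigma$. By $(*)$, (11) and the Arzelà–Ascoli theorem, a minimizer exists. Its $F$-length is at most $C|\sigma|$, where $|\sigma|$ is word length and $C$ is independent of $\sigma$.

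Suppose its projection touches $\partial U$. Take the maximal subarc through such a point that lies outside $\operatorname{int}U_{2\delta}$, and let $\lambda l$ be its $F$-length. Since $|P(b)-P(a)|\le d_F(a,b)+O(1)$, we have $l\ge1/5$. For the same reason, the projection of the subarc consists of at most $20l+1\le25l$ pieces of diameter at most $1/10$.

By (11), the subarc has $L$-length at least $\lambda l/2$. By $(*)$, it can be replaced by a path of $L$-length at most $25C_*\delta\lambda l<\lambda l/2$. This contradicts minimality. So the minimizer lies over the interior of $U$. Since $\eta$ is closed, it is an $F$-geodesic.

**Step 6: entropy.** There are at least $3^j$ classes with $1\le|\sigma|\le j$. Among their minimizers, at least $3^j/(Cj+1)$ have $F$-lengths in a common unit interval.

Fix a small $\varepsilon>0$. Suppose two of these unit speed geodesics stay $\varepsilon$-close in $M$ up to time $Cj$. Then their lifts from $o$ also stay $\varepsilon$-close. So their projected loops are uniformly $O(1/\lambda)$-close, and represent the same $\sigma$.

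Thus these geodesics form a $(Cj,\varepsilon)$-separated set, and the topological entropy is at least $(\log3)/C>0$. ∎

## 6. Proof of Theorem C

Model $\Omega M$ by the monoid of $1$-Lipschitz Moore loops at $q$. Let $\Omega^l$ consist of the loops of duration at most $l$, so that $\Omega^l\cdot\Omega^{l'}\subset\Omega^{l+l'}$. Let $b(l)$ be the rank of $H_*(\Omega^l;k)\to H_*(\Omega M;k)$.

The following is essentially the estimate of Macarini and Schlenk [MS]. We include a proof valid over every field.

**Proposition 6.1.** *There is $c>0$ such that $\int_0^T\operatorname{Vol}(\varphi^tS_q^*M)\,dt\ge c\,b(cT)$ for all large integers $T$.*

*Proof.* Let $x\in\widetilde M$ lift $q$. Let $Z_a(y)$ be the space of sequences $x=x_0,\dots,x_T=y$ with steps of length at most $a$. The kernel $K_1$ is supported in $\{\operatorname{dist}\le r_1\}$, for some $r_1$ smaller than the convexity radius. By Lemma 2.1, restriction in Čech cohomology factors as
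$$H^*(Z_{r_1}(y))\to H^*(K_T(x,y))\to H^*(Z_{r_0}(y)).$$
Subdivision maps the paths from $x$ to $y$ of duration at most $r_0T$ into $Z_{r_0}(y)$. Geodesic interpolation maps $Z_{r_1}(y)$ into the full path space. The composite is homotopic to the inclusion. Summing over the lifts $y$ of a point $q'\in M$ therefore gives
$$\sum_y\dim H^*(K_T(x,y))\ge b(r_0T-\operatorname{diam}M).$$

For almost every $y$, the Reeb chords from $S_x^*\widetilde M$ to $S_y^*\widetilde M$ are nondegenerate, so their lengths $t_i(y)$ are locally smooth functions. The differential $dt_i$ is the terminal covector of the chord. Distinct chords of equal length have distinct terminal covectors. Hence, for almost every $y$, the lengths are pairwise distinct and different from $T$.

For such $y$, the stalk $K_t(x,y)$ vanishes for small $t$ and is locally constant away from the $t_i(y)$. By simplicity, its total dimension changes by at most one at each $t_i(y)$. So the sum above is at most the number of chords from $S_q^*M$ to $S_{q'}^*M$ of length at most $T$. Integrate over $q'$ and apply the area formula. ∎

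Put $\pi=\pi_1M$. By Proposition 6.1, it suffices to bound $b$ from below. Counting components shows that $b(Cn)$ is at least the cardinality of the word ball of radius $n$ in $\pi$. This settles the case $\gamma(\pi)=\infty$.

From now on, $\pi$ has polynomial growth. It is virtually nilpotent by Gromov's theorem. By the Bass–Guivarc'h theorem, its word balls have at least $cn^{\gamma(\pi)}$ elements. By P. Hall's theorem, the ring $k[\pi]$ is Noetherian.

We use the minimal Adams–Hilton model [AH, HL]. This is a quasi-isomorphism of differential graded algebras
$$(T(E),\partial)\to C_*(\Omega\widetilde M;k),$$
where $T(E)$ is a tensor algebra, $\partial$ is decomposable, and $E_j\cong H_{j+1}(\widetilde M;k)$ for $j\ge1$. The induced map $H_j(\Omega\widetilde M;k)\to E_j$ is the homology suspension.

**Case 1: $\dim E<\infty$.** All generators map to chains in a single $\Omega^l$. So every class of degree $j$ is carried by $\Omega^{jl}$; this is a version of Gromov's estimate [Gr]. Multiplying by elements of $\pi$ gives
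$$b(Cn)\ge cn^{\gamma(\pi)}\sum_{j\le n}\dim H_j(\Omega\widetilde M;k).\tag{12}$$
With Proposition 6.1, this proves the inequality of Theorem C in this case.

**Case 2: $\dim E=\infty$.** Since $E_j=0$ for $j\ge d$, there is a least $j$ with $\dim E_j=\infty$. Write $H_i=H_i(\Omega\widetilde M;k)$. The algebra $T(E)$ is finite-dimensional in degrees below $j$, and so is its decomposable part in degree $j$. Hence $H_i$ is finite-dimensional for $i<j$, and the suspension
$$H_j\to H_{j+1}(\widetilde M;k)$$
has finite-dimensional kernel and cokernel.

The suspension is $\pi$-equivariant, for conjugation on the left and deck transformations on the right. Its target is a finitely generated $k[\pi]$-module, because $M$ is a finite complex and $k[\pi]$ is Noetherian. So $H_j$ is finitely generated too.

Let $\mathrm{Prim}\subset H_j$ be the submodule of primitive elements. It is the kernel of the reduced coproduct, which takes values in the finite-dimensional space $\bigoplus_{0<i<j}H_i\otimes H_{j-i}$. Thus $\mathrm{Prim}$ is finitely generated over $k[\pi]$ and infinite-dimensional over $k$.

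Since $\pi$ is virtually polycyclic, we can write $\pi=S\langle g_1\rangle\cdots\langle g_h\rangle$ with $S$ finite. If every $g_i$ acted locally finitely on $\mathrm{Prim}$, then every cyclic submodule would be finite-dimensional. Then $\mathrm{Prim}$ would be finite-dimensional, which is false. So there are $g\in\pi$ and $v\in\mathrm{Prim}$ such that the elements $v_i=g^ivg^{-i}$, $i\ge0$, are linearly independent.

The products $v_{i_1}\cdots v_{i_a}$ with $i_1<\dots<i_a$ are then linearly independent. Indeed, products with different $a$ have different degrees. For fixed $a$, the component of the iterated coproduct in $H_j^{\otimes a}$ is the signed sum of all permutations of $v_{i_1}\otimes\dots\otimes v_{i_a}$. These sums are independent in every characteristic.

Consequently the $2^n$ classes
$$v^{\varepsilon_0}g\,v^{\varepsilon_1}g\cdots v^{\varepsilon_{n-1}}g=v_0^{\varepsilon_0}v_1^{\varepsilon_1}\cdots v_{n-1}^{\varepsilon_{n-1}}\,g^n,\qquad\varepsilon_i\in\{0,1\},$$
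are linearly independent in $H_*(\Omega M;k)$. The expression on the left shows that they are carried by $\Omega^{Cn}$. So $b(Cn)\ge2^n$.

By Proposition 6.1, the fibre $S_q^*M$ has positive exponential volume growth. Its slow volume growth is therefore infinite, and the topological entropy is positive by Yomdin's theorem [Y]. This proves Theorem C. ∎

**Corollary 6.2.** *Suppose that $\pi_1M$ does not have intermediate growth, and that some Reeb flow on $S^*M$ has zero topological entropy. Then $H_*(\widetilde M;k)$ is finite-dimensional for every field $k$, and $\widetilde M$ has the rational homotopy type of a finite elliptic complex.*

*Proof.* By Yomdin's theorem and Proposition 6.1, $b$ grows subexponentially. So $\pi_1M$ has polynomial growth, and Theorem C gives the first assertion. By (12), the rational Betti numbers of $\Omega\widetilde M$ grow subexponentially. A simply connected space with finite-dimensional rational homology is either rationally elliptic or has exponentially growing loop space homology [FHT, §33]. This gives the second assertion. ∎
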